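\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\fy}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\LR}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}{Definition}[section]

\title[Decay of the false vacuum]{Decay of the false vacuum for the\\ quartic Klein--Gordon model in 3D}
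\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the real Klein--Gordon equation in three dimensions with an asymmetric quartic double-well potential, without symmetry and without passing to a thin-wall limit. We prove that every solution of finite energy either has bounded kinetic energy on time average, or converts the interior of a light cone into the true vacuum. In the second case the front stays at bounded distance from the cone in every direction. The data of this type form an open set, which contains all nonzero data of nonpositive energy. For energies at most slightly above that of the critical bubble we give a sharp criterion for the conversion: a solution which has crossed the barrier never comes back, and the true vacuum spreads at the speed of light. The proof adapts the one-pass theorem of Nakanishi and Schlag. The main new difficulty is that no solution blows up, so that the usual concavity argument is unavailable. We replace it by a virial identity on hyperboloids, and by the observation that conservation of momentum forbids the coexistence of phases on large scales.
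\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The real Klein--Gordon equation
\begin{equation}\label{KG}
\p_t^2u-\Delta u+V'(u)=0,\qquad V(u)=\frac\mu2u^2-\frac13u^3+\frac14u^4,\qquad 0<\mu<\frac29,
\end{equation}
is globally well posed for $\vec u=(u,u_t)$ in $\HH=H^1(\R^3)\times L^2(\R^3)$. This follows from $H^1\subset L^6$, the bound $V(u)\ge-Cu^2$, and Gronwall's inequality. With $\p u=(u_t,\na u)$ and $e=\frac12|\p u|^2+V(u)$, the energy and the momentum
\[
E=\int e\,dx,\qquad P=\int u_t\na u\,dx
\]
are conserved. The potential has three critical points: the \emph{false vacuum} $0$, a local maximum at which $V>0$, and the \emph{true vacuum} $b>0$, at which $V(b)<0$. Every quartic polynomial with two wells of different depths can be normalized in this way. Solutions in $\HH$ are in the false vacuum at spatial infinity.

Eq.~\eqref{KG} is the basic relativistic model of a first order phase transition. Kobzarev, Okun, Voloshin~\cite{KOV} and Coleman~\cite{Co} predicted that a sufficiently large bubble of true vacuum expands forever, that its wall approaches the speed of light, and that the wall carries the energy which is released. Their analysis concerns Lorentz invariant solutions, for which \eqref{KG} is an ODE, and the approximation of a thin wall. The bubble of critical size, see Linde~\cite{Li}, is the positive decaying solution $Q$ of
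\begin{equation}\label{Qeq}
-\Delta Q+V'(Q)=0 .
\end{equation}
The problem we address is whether this picture is valid for general solutions of the PDE. Does a supercritical bubble keep growing when it is deformed, has a thick wall, and is surrounded by radiation? Does it leave the true vacuum behind, rather than a mixture of phases? And where is the threshold?

In the presence of dissipation such questions are well understood, see Aronson, Weinberger~\cite{AW} for parabolic equations and Gallay, Joly~\cite{GJ} for the damped wave equation on the line. Those results rest on the maximum principle or on the decay of an energy. For the conservative equation, the closest work is that of Galv\~ao-Sousa, Jerrard~\cite{GSJ}, following Jerrard~\cite{Je}. They derive the accelerated motion of the wall for well-prepared data in a singular limit, on bounded time intervals. We are not aware of any earlier result which describes the long-time growth of the bubble for an open set of data.

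In a different direction, there is a complete theory near the ground state for focusing power nonlinearities. Below the ground state energy, Payne, Sattinger~\cite{PS} found two invariant regions, with global existence in one and blow-up in the other; see Ibrahim, Masmoudi, Nakanishi~\cite{IMN} for scattering. Nakanishi, Schlag~\cite{NS1,NS2,NS3} went slightly above that energy by means of their one-pass theorem, which states that a solution cannot leave a small neighborhood of the ground states and then come back to it. For recent developments see Guo, Nakanishi~\cite{GN} and G\'omez, Krieger~\cite{GK}. For the Klein--Gordon equation, the fate of the solutions on the unstable side is decided in these works by a concavity argument as in Levine~\cite{Le}, which produces blow-up. Nothing of this kind can hold for~\eqref{KG}.

In this paper we answer the three questions above. We use the following terminology.

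\begin{defn}
A solution $u$ of \eqref{KG} \emph{invades} if for every $\theta\in(0,1)$
\begin{equation}\label{inv}
\lim_{t\to\infty}\frac1{t^3}\int_{|x|<\theta t}\bigl(|\p u|^2+|u-b|^2+|u-b|^4\bigr)\,dx=0 .
\end{equation}
\end{defn}

The energy in $|x|<\theta t$ is then $\frac{4\pi}3V(b)\theta^3t^3+o(t^3)$. The opposite amount is therefore carried by the shell between this ball and the light cone. Our first result holds at all energies.

\begin{thm}\label{thm:all}
There is a constant $C_0$ such that every solution of \eqref{KG} with data in $\HH$ satisfies exactly one of the following:
\begin{enumerate}
\item $u$ invades,
\item $\displaystyle\limsup_{T\to\infty}\frac1T\int_0^T\|\p u(t)\|_2^2\,dt\le C_0E$.
\end{enumerate}
The set of data of type $(1)$ is open in $\HH$, and it contains all nonzero data with $E\le0$.
\end{thm}

Coleman's Lorentz invariant bubble has zero energy, so its invasion is stable under arbitrary small perturbations in $\HH$. The wall of that solution is asymptotic to a light cone. The next theorem shows that the lag behind the cone is bounded in general, and not merely $o(t)$.

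\begin{thm}\label{thm:front}
If $u$ invades, then there is $m>0$ such that for all $t\ge m$ and all unit vectors $\omega\in\R^3$
\[
\bigl|\{x \mid V(u(t,x))<0,\ \ x\cdot\omega>t-m,\ \ |x|<t+m\}\bigr|\ge1 .
\]
\end{thm}

Next we locate the threshold. Let
\[
A(\fy):=\|\na\fy\|_2^2,\qquad A_Q:=A(Q),\qquad J:=E(Q,0),
\]
\[
d_Q(\vec u):=\inf_{z\in\R^3}\|\vec u-(Q(\cdot-z),0)\|_{\HH}.
\]
At energies close to $J$, the false vacuum lies in the well $\{A<A_Q\}$, which communicates with $\{A>A_Q\}$ only through a narrow pass around the translates of $Q$.

\begin{thm}\label{thm:above}
There exist $\e_*>0$ and $C_Q>1$ with the following property. Let $0<\e\le\e_*$, let $u$ be a solution with $E\le J+\e^2$, and put
\[
\cO_\e:=\{\vec u\in\HH\mid A(u)>A_Q,\ \ d_Q(\vec u)>C_Q\e\}.
\]
Then exactly one of the following holds:
\begin{enumerate}
\item $u$ invades, and $\vec u(t)\in\cO_\e$ for all large $t$,
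\item $\vec u(t)\notin\cO_\e$ for all large $t$, and $\sup_{t\ge0}\|\vec u(t)\|_\HH<\infty$.
\end{enumerate}
Moreover, if $A(u(t_0))\le A_Q$ or $d_Q(\vec u(t_0))\le\e$ for some $t_0$, and if $\vec u(t_1)\in\cO_\e$ for a single $t_1>t_0$, then $(1)$ holds.
\end{thm}

In other words, crossing the barrier is irreversible. In particular, $J$ is the exact activation energy of the transition.

\begin{cor}\label{cor}
Let $u$ be a solution of \eqref{KG}.
\begin{enumerate}
\item If $E\le J$ and $A(u(0))<A_Q$, then $\vec u$ is bounded in $\HH$ on $\R$.
\item If $E<J$ and $A(u(0))>A_Q$, then both $u(t)$ and $u(-t)$ invade.
\item If $E=J$ and $A(u(0))>A_Q$, then either $u$ invades or $d_Q(\vec u(t))\to0$ as $t\to\infty$.
\item For every $\e>0$ there is an invading solution with $E<J+\e^2$ and $A(u(0))<A_Q$.
\end{enumerate}
\end{cor}

We emphasize what is not proved. We do not describe the dynamics inside the well, where long-lived oscillons are observed~\cite{CoGM}. In particular, we neither prove scattering there, nor exclude that a solution returns from the well to the pass. Thus our one-pass theorem is one-sided, and we do not obtain the nine sets of~\cite{NS2}. At large energies, the bound in Theorem~\ref{thm:all}(2) holds only on average.

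The guiding idea is taken from~\cite{NS2}. Close to the ground state the linearized structure controls a virial functional, away from it the variational structure does, and the boundary terms of the virial identity are too small to pay for an excursion. Here this shows that a solution which has left the pass stays in a region $A\ge A_Q+\ka$. That is far from invasion. Free radiation moving near the speed of light also makes the virial grow linearly, so no contradiction arises even if the solution is bounded.

The new step is to run the virial argument a second time, on hyperboloids with a vertex in the distant past. The virial is the first order change in the energy when a time slice is bent into a hyperboloid. The inequality which forbids the return therefore also pushes the hyperboloidal energy \emph{below} $J$. Since the variational characterization of $Q$ carries over to hyperbolic space, this energy then becomes negative. Negative hyperboloidal energy forces the pressure to be negative on the scale of the whole cone, and conservation of momentum forces the pressure to be constant there.

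Hyperboloidal energies for the Klein--Gordon equation go back to Klainerman~\cite{Kl}. Our monotone functional is a forward-in-time relative of the Lyapunov functional of Antonini, Merle~\cite{AM}. Alternative (2) in Theorem~\ref{thm:all} is analogous to a bound of Duyckaerts, Kenig, Merle~\cite{DKM} for global solutions of the critical wave equation. Lemma~\ref{lem:CZ} is a form of Allard's constancy lemma~\cite{Al}.

The paper is organized as follows. Section~\ref{sec:Q} contains the variational and spectral facts about $Q$. Section~\ref{sec:one} proves the one-pass theorem. Section~\ref{sec:hyp} develops the virial identity on hyperboloids and derives a criterion for invasion, which is verified outside the well in Section~\ref{sec:out}. The theorems are proved in Section~\ref{sec:proofs}. The appendices contain two auxiliary estimates and a table of notation.

Implicit constants may depend on $\mu$. All multiplier identities are first derived for data in $C_c^\infty$, and then extended by density. This is legitimate since $V'(u)\in L^1_{loc}L^2$: by the linear energy estimate, the $H^1\times L^2$ traces of a solution on a compact piece of a spacelike hypersurface depend continuously on the data and on the hypersurface.

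\section{The critical bubble and its linearized operator}\label{sec:Q}

We use the following result of Lewin, Rota Nodari~\cite{LRN} on the double-power equation, with the exponents $3$ and $2$. For $0<\mu<2/9$, equation \eqref{Qeq} has, up to translation, exactly one positive solution which tends to zero at infinity. It is radial and decays exponentially together with its derivatives. The kernel in $L^2(\R^3)$ of
\[
\mathcal L:=-\Delta+V''(Q)
\]
is spanned by $\p_1Q,\p_2Q,\p_3Q$.

The first lemma is the characterization of $Q$ due to Coleman, Glaser, Martin~\cite{CGM} and Berestycki, Lions~\cite{BL}, in the form that we need. We will often use the pointwise bound
\begin{equation}\label{Vlow}
V(u)\ge\frac\mu4u^2-Cu^6 .
\end{equation}

\begin{lem}\label{lem:var}
One has $J=A_Q/3$, and for all $\fy\in H^1(\R^3)$
\begin{equation}\label{sharp}
\frac12A(\fy)+\int V(\fy)\,dx\ge g(A(\fy)),\qquad g(A):=\frac A2-\frac{A^3}{6A_Q^2}.
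\end{equation}
If $A(\fy_n)\to A_Q$ and $\limsup E(\fy_n,\psi_n)\le J$, then $d_Q(\fy_n,\psi_n)\to0$.
\end{lem}

Note that $g\ge0$ on $[0,A_Q]$, and that $g$ attains its maximum $J$ on $[0,\infty)$ at $A_Q$.

\begin{proof}
The quotient $-A(\fy)^{-3}\int V(\fy)$ is invariant under $\fy\mapsto\fy(\la\,\cdot)$. Its supremum $S$ is finite by \eqref{Vlow}, and positive since $V(b)<0$. Let $\fy_n$ be a maximizing sequence with $A(\fy_n)\to A_*:=(6S)^{-1/2}$. It is bounded in $H^1$ by \eqref{Vlow}, and $\|\fy_n\|_3\gec1$. After translations and extraction it therefore converges weakly and a.e.\ to some $\fy\ne0$, see~\cite{Lions}. By the Brezis--Lieb lemma~\cite{BrL}, both $A$ and $\int V$ split between $\fy$ and $r_n:=\fy_n-\fy$. Hence
\[
SA_*^3\le SA(\fy)^3+S(A_*-A(\fy))^3,
\]
which forces $A(\fy)=A_*$. Then $A(r_n)\to0$ and $\limsup\int V(r_n)\le0$, so $r_n\to0$ in $H^1$ by \eqref{Vlow}.

Thus $\fy$ is a maximizer. It is nonnegative since $V(-u)>V(u)$ for $u>0$, and it solves $V'(\fy)=6SA_*^2\Delta\fy=\Delta\fy$. By elliptic regularity, the maximum principle and uniqueness, $\fy$ is a translate of $Q$. So $A_*=A_Q$, which gives \eqref{sharp} and $J=A_Q/3$. In the last assertion, \eqref{sharp} shows that $\psi_n\to0$ in $L^2$ and that $\fy_n$ is maximizing, so the preceding argument applies to every subsequence.
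\end{proof}

The next lemma shows that $A-A_Q$ controls the distance to the critical bubbles, both near them and far from them.

\begin{lem}\label{lem:coer}
There are $c_1,\e_1\in(0,1)$ such that if $0<\e\le\e_1$, $E(\vec u)\le J+\e^2$ and $d_Q(\vec u)\ge\e/c_1$, then
\[
|A(u)-A_Q|\ge c_1\min(d_Q(\vec u),1).
\]
\end{lem}

\begin{proof}
Let $\LR{\cdot,\cdot}$ be the $L^2$ product. If $\LR{\Delta Q,v}=0$, then $A(Q+\la v)=A_Q+O(\la^2)$. Hence \eqref{sharp} gives $E(Q+\la v,0)\ge J-O(\la^4)$, and so
\begin{equation}\label{Lpos}
\LR{\Delta Q,v}=0\implies\LR{\mathcal Lv,v}\ge0 .
\end{equation}
In the case of equality, $\mathcal Lv=\alpha\Delta Q$ for some $\alpha\in\R$. Scaling in \eqref{Qeq} and integration by parts give
\begin{equation}\label{scal}
\mathcal L(x\cdot\na Q)=-2\Delta Q,\qquad\LR{\Delta Q,x\cdot\na Q}=A_Q/2 .
\end{equation}
Thus $v+\frac\alpha2x\cdot\na Q\in\ker\mathcal L$. Pairing with $\Delta Q$ yields $\alpha=0$, so $v\in\ker\mathcal L$. Since $\mathcal L$ is a relatively compact perturbation of $-\Delta+\mu$, it follows that
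\[
\LR{\mathcal Lv,v}\ge c\|v\|_{H^1}^2-C\LR{\Delta Q,v}^2
\]
for all $v$ which are orthogonal in $H^1$ to $\ker\mathcal L$.

Suppose that $d:=d_Q(\vec u)\le\delta_0$, with $\delta_0$ small. After a translation, the distance is attained at $Q$, and $v:=u-Q$ has this orthogonality. We have
\begin{align*}
E-J&=\tfrac12\|u_t\|_2^2+\tfrac12\LR{\mathcal Lv,v}+O(d^3),\\
A(u)-A_Q&=-2\LR{\Delta Q,v}+O(d^2).
\end{align*}
Therefore $d^2\lec\e^2+|A(u)-A_Q|^2$, which is the claim for small $c_1$. If $d\ge\delta_0$ and $\e_1$ is small, then $|A(u)-A_Q|\gec1$ by the last part of Lemma~\ref{lem:var}.
\end{proof}

\section{A virial estimate and the one-pass theorem}\label{sec:one}

In this section we show that there are no long excursions from the pass into the region $A>A_Q$. Since the velocity of the bubble is not zero in general, we use a moving center and control it by the center of energy, in the spirit of~\cite{NS3}. We write $d(t)=d_Q(\vec u(t))$.

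\begin{thm}\label{thm:onepass}
There are $R_*,c_*\in(0,1)$ and $C_*>1$ such that the following holds. Let $0<R\le R_*$, and let $u$ be a solution with $E\le J+(c_*R)^2$. Suppose that $d(t_1)=d(t_2)=R$, and that $d(t)\ge R$ and $A(u(t))>A_Q$ on $[t_1,t_2]$. Then $d(t)\le C_*R$ on $[t_1,t_2]$. The constant $c_*$ may be replaced by any smaller one.
\end{thm}

\begin{proof}
The flow is Lipschitz near the static solution $Q$ on unit time intervals, in both time directions. Hence
\begin{equation}\label{gron}
d(t)\gec\min(d(t'),1)\qquad(|t-t'|\le1).
\end{equation}
This settles the case $t_2-t_1\le1$, so let $t_2-t_1>1$.

Let $Q(\cdot-z_j)$ realize the distance at time $t_j$, and let $z(t)$ be the affine path with $z(t_j)=z_j$. Choose $\rho\simeq\log(1/R)$ so large that the $H^1$ norm of $Q$ on $|x|>\rho-1$ is at most $R$. Put
\[
r(t):=\rho+(1+|\dot z|)\min(t-t_1,t_2-t).
\]
If $|x-z(t)|\ge r(t)$, then $|x-z_j|\ge\rho+|t-t_j|$, where $t_j$ is the endpoint closer to $t$. Lemma~\ref{lem:ext}, applied forward from $t_1$ and backward from $t_2$, yields
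\begin{equation}\label{extR}
\int_{|x-z(t)|\ge r(t)}\bigl(|\p u|^2+|V(u)|\bigr)\,dx\lec R^2\qquad(t_1\le t\le t_2).
\end{equation}
Let $\phi$ be a smooth radial cut-off, equal to $1$ on $|x|\le1$ and to $0$ on $|x|\ge2$, and define
\[
\xi(t,x):=(x-z(t))\,\phi\bigl((x-z(t))/r(t)\bigr).
\]
Then $|\na\xi|\lec1$ and $|\p_t\xi|\lec1+|\dot z|$. We use the local conservation laws
\begin{equation}\label{cons}
\p_te=\dv(u_t\na u),\qquad\p_t(u_t\p_ju)=\dv(\p_ju\na u)+\p_j(u_t^2-e).
\end{equation}
Together with \eqref{extR} they give
\begin{align}
\frac d{dt}\int\xi e\,dx&=-E\dot z-P+O((1+|\dot z|)R^2),\label{coe}\\
\frac d{dt}\int u_t\,\xi\cdot\na u\,dx&=-\bigl(3\|u_t\|_2^2+A(u)-3E\bigr)-\dot z\cdot P+O((1+|\dot z|)R^2).\label{vir}
\end{align}
At $t=t_j$ we expand around $Q(\cdot-z_j)$. In both integrals on the left the term of order zero vanishes, in the first one because $Q$ is radial. The linear terms are $O(R)$ by the decay of $Q$, and the remaining ones are $O(\rho R^2)$. So both integrals are $O(R)$ at $t_1$ and $t_2$.

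Moreover, $|P|\lec R$ and $E\ge J/2$, as we see at time $t_1$. Integrating \eqref{coe} therefore gives $|\dot z|\lec R$, and the last two terms in \eqref{vir} are $O(R^2)$. If $c_*\le c_1$ and $R_*\le\e_1$, then Lemma~\ref{lem:coer} and $A_Q=3J$ imply
\[
A(u)-3E\ge c_1\min(d,1)-3R^2 .
\]
Since $d\ge R$, the terms of size $R^2$ are absorbed for small $R_*$. Integrating \eqref{vir}, we obtain
\[
\int_{t_1}^{t_2}\min(d(t),1)\,dt\lec R .
\]
By \eqref{gron}, this implies $\min(d,1)\lec R$ on $[t_1,t_2]$, as claimed.
\end{proof}

\section{The virial identity on hyperboloids}\label{sec:hyp}

Fix a solution $u$ and a large $T$. We use the vertex $(t,x)=(-T,0)$ and set
\[
s:=t+T,\qquad\Gamma:=\{|x|<s\},\qquad\tau:=\sqrt{s^2-|x|^2}.
\]
In $\Gamma$ the Minkowski metric is $-d\tau^2+\tau^2h$, where $h$ is the metric of the hyperbolic space $\Hy$. We write $dh$ for its volume element. The level set $\Sigma_\tau$ has the volume element $d\Sigma=\tau^3dh$ and the unit normal $n=(s,x)/\tau$, and $dx\,dt=d\Sigma\,d\tau$. It lies in $t\ge0$ if $\tau\ge T$. Let $D$ be the gradient on $\Sigma_\tau$ in the induced metric. Then
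\begin{equation}\label{frame}
u_\tau=\frac{su_t+x\cdot\na u}\tau,\qquad|Du|^2=|\na u|^2-u_t^2+u_\tau^2 .
\end{equation}
For each $\theta<1$ one has $u_\tau^2+|Du|^2\simeq|\p u|^2$ on $|x|\le\theta s$.

Equation \eqref{KG} reads $u_{\tau\tau}+3\tau^{-1}u_\tau-\tau^{-2}\Delta_hu+V'(u)=0$. Hence the density $\fe:=\frac12u_\tau^2+\frac12|Du|^2+V(u)$ satisfies
\[
\p_\tau\fe=\tau^{-2}\dv_h(u_\tau\na_hu)-\tau^{-1}(3u_\tau^2+|Du|^2).
\]
Let $\tau_1\ge T$, and let $\psi$ be a Lipschitz function whose support meets $\{t\ge0,\ \tau\le\tau_1\}$ in a compact subset of $\Gamma$. The divergence theorem gives
\begin{equation}\label{id}
\begin{split}
&\int_{\Sigma_{\tau_1}}\psi\fe\,dh=\int_{t=0}\frac\psi{\tau^4}\,(Te+u_t\,x\cdot\na u)\,dx\\
&\quad+\iint_{t>0,\ \tau<\tau_1}\Bigl[\frac{\psi_\tau\fe-u_\tau D\psi\cdot Du}{\tau^3}-\frac\psi{\tau^4}(3u_\tau^2+|Du|^2)\Bigr]dx\,dt .
\end{split}
\end{equation}
Observe that the virial appears in the first line, and that the last term is the counterpart of $3\|u_t\|_2^2+A(u)$ in \eqref{vir}.

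We take $\psi=\zeta\chi$, where for a parameter $L\ge2$
\[
\zeta:=\zeta_0\Bigl(\frac{|x|-t}T\Bigr),\qquad\chi:=\min\Bigl(1,\frac{L\tau}s\Bigr)^3 .
\]
Here $\zeta_0$ is smooth and nonincreasing, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Since $s/\tau=\cosh\varrho$, with $\varrho$ the distance to the origin of $\Hy$, we have
\[
\chi_\tau=0,\qquad|D\chi|\le3\chi/\tau,\qquad\int_{\Hy}\chi\,dh<\infty .
\]
On the support of $\zeta$ in $t\ge0$ one has $s-|x|\ge T/2$, and so
\begin{equation}\label{supp}
\tau^2\ge Ts/2 .
\end{equation}
Define
\[
F(\tau)=F_{T,L}(\tau):=\int_{\Sigma_\tau}\zeta\chi\fe\,dh,\qquad
\cD:=\frac{\zeta\chi}{\tau^4}(3u_\tau^2+|Du|^2)+\frac\zeta{\tau^3}u_\tau D\chi\cdot Du .
\]
The form $3\alpha^2+\beta^2-3\alpha\beta$ is positive definite. This is the reason for the exponent $3$ in $\chi$, which is at the same time large enough for integrability. We obtain
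\begin{equation}\label{Dpos}
\cD\gec\zeta\chi\tau^{-4}(u_\tau^2+|Du|^2),\qquad F(\tau)\ge V(b)\int_{\Hy}\chi\,dh>-\infty .
\end{equation}
Finally, let $\eta(R)$ and $\eta_0$ be as in Lemma~\ref{lem:ext}. We call $T>8$ \emph{admissible} if $\eta(T/8)<\eta_0$. All large $T$ are admissible.

\begin{lem}\label{lem:mono}
There is a constant $C_1$ such that for admissible $T$ and all $\tau_1\ge T$
\begin{equation}\label{mono}
\Bigl|\,T^3F(\tau_1)+T^3\iint_{t>0,\ \tau<\tau_1}\cD\,dx\,dt-E_T\Bigr|\le C_1L^3\eta(T/8)^2,
\end{equation}
where $E_T$ does not depend on $\tau_1$, and $E_T\to E$ as $T\to\infty$.
\end{lem}

\begin{proof}
Let $E_T$ be $T^3$ times the integral over $t=0$ in \eqref{id}. On its domain we have $|x|\le T/2$ and $\chi=1$, so $E_T\to E$ by dominated convergence.

It remains to bound the terms of \eqref{id} in which $\zeta$ is differentiated. Up to sign, $\zeta_\tau\fe-u_\tau D\zeta\cdot Du$ is the energy-momentum tensor evaluated on $n$ and on the Minkowski gradient of $\zeta$. In Cartesian components it is therefore bounded by
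\[
C\,\frac s\tau\,\frac1T\,\bigl(|\p u|^2+|V(u)|\bigr).
\]
It is supported in $T/4\le|x|-t\le T/2$, where $\tau^2\simeq Ts$ and $\chi\lec L^3(T/s)^{3/2}$. By Lemma~\ref{lem:ext}, its total contribution to \eqref{id} is at most
\[
CL^3\eta(T/8)^2\,T^{-3}\int_T^\infty(T/s)^{3/2}\,\frac{ds}s\lec L^3\eta(T/8)^2\,T^{-3}.\qedhere
\]
\end{proof}

The following criterion is the heart of the paper.

\begin{prop}\label{prop:crit}
Suppose that for some $L\ge2$, some admissible $T$ and some $\tau_0\ge T$
\begin{equation}\label{crit}
T^3F_{T,L}(\tau_0)<-2C_1L^3\eta(T/8)^2 .
\end{equation}
Then $u$ invades.
\end{prop}

\begin{proof}
By \eqref{Dpos}, \eqref{mono} and \eqref{crit},
\begin{equation}\label{neg}
\sup_{\tau\ge\tau_0}F(\tau)<0,\qquad\iint_{t>0}\cD\,dx\,dt<\infty .
\end{equation}
We use the coordinates $X=(s,x)$ and write $u_\la(X)=u(\la X)$. Let $\mathcal K\subset\Gamma$ be compact. On $\la\mathcal K$ we have $\zeta=1$, $\chi\simeq1$ and $\tau\simeq\la$ for large $\la$. Thus $\cD\gec\la^{-4}|\p u|^2$ there, and \eqref{neg} implies
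\begin{equation}\label{der}
(\p u)(\la X)\to0\quad\text{in }L^2_{loc}(\Gamma)\quad(\la\to\infty).
\end{equation}
Below, convergence in measure is meant locally in $\Gamma$. For $0\le\phi\in C_c^\infty(\Gamma)$ we write $\phi^\la(X)=\phi(X/\la)$.

\emph{Step 1: $u_\la$ approaches the critical points of $V$.} The function $f(u):=V'(u)(1+u^2)^{-3/2}$ and its derivative are bounded. Testing \eqref{KG} with $\phi^\la f(u)$ gives
\[
\iint\phi^\la f(u)V'(u)=\iint\phi^\la f'(u)(u_t^2-|\na u|^2)+\iint f(u)(\phi^\la_tu_t-\na\phi^\la\cdot\na u).
\]
The right-hand side is $o(\la^4)$ by \eqref{der}. The function $fV'$ is nonnegative, and it is bounded below outside any neighborhood of $\{V'=0\}$. Hence the distance from $u_\la$ to the finite set $\{V'=0\}$ tends to zero in measure.

\emph{Step 2: only one phase survives.} The conservation laws \eqref{cons} can be written as
\[
\na_X V(u)=\dv_X S,
\]
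where $S$ is a $4\times4$ matrix whose entries are quadratic forms in $\p u$. This equation also holds for $V(u_\la)$ and $S(\la X)$, and $S(\la X)\to0$ in $L^1_{loc}(\Gamma)$ by \eqref{der}. By Lemma~\ref{lem:CZ}, on every sufficiently small ball there are constants $c_\la$ such that $V(u_\la)-c_\la\to0$ in measure. Since $\Gamma$ is connected, we conclude from Step~1 that every sequence $\la\to\infty$ has a subsequence along which $V(u_\la)$ converges in measure on $\Gamma$ to a single critical value $c$ of $V$.

\emph{Step 3: this phase is the true vacuum.} We have $\zeta\chi\fe\ge\zeta\chi V(u)\ge\chi V(b)$, the weight $\chi$ is integrable on $\Hy$, and $\zeta(\la X)\to1$ in $\Gamma$. Fatou's lemma gives, along the subsequence,
\[
c\int_{\Hy}\chi\,dh\le\liminf_{\la\to\infty}\int_1^2F(\la\si)\,d\si<0 .
\]
The only negative critical value is $V(b)$, and it is attained only at $b$. Hence $u_\la\to b$ in measure as $\la\to\infty$, without passing to a subsequence.

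\emph{Step 4: convergence at fixed times.} Let $w=u-b$. Then
\[
wV'(u)=u_t^2-|\na u|^2-\tfrac12(\p_t^2-\Delta)w^2,\qquad wV'(u)\ge\tfrac12w^4-C\min(|w|,1).
\]
Take $\phi$ to be the fourth power of a cut-off function, so that $|(\p_t^2-\Delta)\phi^\la|\lec\la^{-2}(\phi^\la)^{1/2}$. By \eqref{der}, Step~3 and the Cauchy--Schwarz inequality,
\[
\iint\phi^\la w^4\lec o(\la^4)+\Bigl(\iint\phi^\la w^4\Bigr)^{1/2}.
\]
So this integral is $o(\la^4)$. Since
\[
\tilde e:=e-V(b)\simeq|\p u|^2+w^2+w^4,
\]
we obtain $\iint_{\la\mathcal K}\tilde e=o(\la^4)$ for every compact $\mathcal K\subset\Gamma$.

Now $\p_t\tilde e=\dv(u_t\na u)$ and $|u_t\na u|\le\tilde e$. Given $\theta<1$, let $\si=(1-\theta)/4$. The energy inequality on backward cones yields
\[
\int_{|x|<\theta t}\tilde e(t)\,dx\le\frac1{\si t}\int_{(1-\si)t}^t\int_{|x|<(\theta+\si)t}\tilde e(t')\,dx\,dt'=o(t^3),
\]
because $\theta+\si<1-\si$. This is \eqref{inv}.
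\end{proof}

\section{Invasion for solutions outside the well}\label{sec:out}

We now show that a solution which stays away from the pass on the side $A>A_Q$ satisfies \eqref{crit}. We need the analogue of \eqref{sharp} on $\Sigma_\tau$, which is a hyperbolic space of curvature $-\tau^{-2}$. The Euclidean isoperimetric inequality holds there. By symmetrization, see~\cite[Chapter~8]{He}, every compactly supported $\fy\in H^1(\Sigma_\tau)$ admits a function $\fy^*$ on $\R^3$ which is equimeasurable with $|\fy|$ and satisfies $\|\na\fy^*\|_{L^2(\R^3)}\le\|D\fy\|_{L^2(\Sigma_\tau)}$. Since $V(\fy)\ge V(|\fy|)$, we infer from \eqref{sharp} that
\begin{equation}\label{sharpH}
\int_{\Sigma_\tau}V(\fy)\,d\Sigma\ge-\frac1{6A_Q^2}\Bigl(\int_{\Sigma_\tau}|D\fy|^2\,d\Sigma\Bigr)^3 .
\end{equation}

\begin{prop}\label{prop:out}
There is $c_0>0$ such that if $0<\ka\le1$, $E\le J+c_0\ka^2$, and $A(u(t))\ge A_Q+\ka$ for all $t\ge0$, then $u$ invades.
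\end{prop}

\begin{proof}
Let $\si=c_2\ka$ and $\delta=\si\ka/2$. The constant $c_2$ will be small, and $c_0\ll c_2$. Fix $\Lambda\ge2$ with $(\Lambda/2)^3\delta\ge J+1$, and take $L=2\Lambda$. All of these are independent of $T$. Throughout, $o(1)$ refers to $T\to\infty$, uniformly for $T\le\tau\le\Lambda T$, and the constants $C$ depend only on $\mu$.

By \eqref{supp}, on the support of $\zeta$ in $\{t\ge0,\ \tau\le\Lambda T\}$ we have $s/\tau\le2\Lambda$, and so $\chi=1$. Put
\begin{gather*}
\cE(\tau):=\tau^3F(\tau)=\int_{\Sigma_\tau}\zeta\fe\,d\Sigma,\\
a(\tau):=\int_{\Sigma_\tau}|D(\zeta u)|^2\,d\Sigma,\qquad k(\tau):=\int_{\Sigma_\tau}\zeta u_\tau^2\,d\Sigma .
\end{gather*}
These are continuous functions of $\tau$. Lemma~\ref{lem:mono} becomes
\begin{equation}\label{E1}
\frac{T^3}{\tau_1^3}\cE(\tau_1)=E-T^3\iint_{t>0,\ \tau<\tau_1}\frac\zeta{\tau^4}(3u_\tau^2+|Du|^2)\,dx\,dt+o(1).
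\end{equation}
On the support of $\zeta$, the hyperboloid $\Sigma_\tau$ is part of a graph $t=H(x)\ge0$ whose slope is at most some $\theta(\Lambda)<1$. Where $\zeta\ne1$ one has $|x|\ge t+T/4$, so Lemma~\ref{lem:ext} shows that this region contributes $o(1)$ to all the integrals above. Applying \eqref{sharpH} to $\zeta u$, we obtain
\begin{equation}\label{E2}
\int_{\Sigma_\tau}\zeta|Du|^2\,d\Sigma=a(\tau)+o(1),\qquad\cE(\tau)\ge\frac12k(\tau)+g(a(\tau))-o(1).
\end{equation}

\emph{Step 1: the hyperboloidal energy drops below $J$.} In the region
\[
\Omega:=\{0<t<2\si T,\ |x|<t+\si T\}
\]
we have $\zeta=1$, $|x|\le3\si s$ and $(1-9\si^2)s\le\tau\le s$. By \eqref{frame},
\begin{equation}\label{cmp}
|\na u|^2\le|Du|^2+C\si(u_\tau^2+|Du|^2)\quad\text{in }\Omega .
\end{equation}
On the other hand, the hypothesis and Lemma~\ref{lem:ext} give, uniformly in $t\ge0$,
\begin{equation}\label{flat}
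\int_{|x|<t+\si T}|\na u(t)|^2\,dx\ge A_Q+\ka-o(1).
\end{equation}
Let $\tau_1=(1+\si')T$ with $\si\le\si'\le2\si$. The set $\Omega\cap\{t<\si'T\}$ lies below $\Sigma_{\tau_1}$. Using \eqref{cmp} and \eqref{flat} in \eqref{E1}, and then $A_Q=3J$, we find
\begin{align*}
\cE(\tau_1)&\le(1+\si')^3\bigl[J+c_0\ka^2-\si'(1-C\si)(A_Q+\ka)\bigr]+o(1)\\
&\le J-\si\ka+C\si^2+Cc_0\ka^2+o(1).
\end{align*}
Hence, by the choice of $c_2$ and $c_0$, for large $T$
\begin{equation}\label{sub}
\cE(\tau)\le J-\delta\qquad\text{for all }\tau\in I:=[(1+\si)T,(1+2\si)T].
\end{equation}

\emph{Step 2: the hyperboloids are outside the well.} Since $g(A_Q)=J$, it follows from \eqref{E2} and \eqref{sub} that $a\ne A_Q$ on $I$. Suppose that $a<A_Q$ on $I$. Then $g(a)\ge0$, and so $k\le2J$ on $I$. The set
\[
\Omega':=\Omega\cap\{t>(\si+20\si^2)T\}
\]
is contained in $\{\tau\in I\}$. By \eqref{cmp} and \eqref{E2},
\[
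\iint_{\Omega'}|\na u|^2\,dx\,dt\le\si T\,(A_Q+C\si+o(1)).
\]
By \eqref{flat}, the same integral is at least $\si T(1-20\si)(A_Q+\ka-o(1))$. This is a contradiction if $c_2$ is small. Therefore $a>A_Q$ on $I$.

\emph{Step 3: the energy becomes negative.} Let $\tau_1=(1+\si)T$, and let $\tau_2\le\Lambda T$ be such that $a\ge A_Q=3J$ on $[\tau_1,\tau_2]$. Subtracting \eqref{E1} at $\tau_1$ from \eqref{E1} at $\tau_2$ and using \eqref{E2}, we get
\[
\frac{\cE(\tau_2)}{\tau_2^3}\le\frac{\cE(\tau_1)}{\tau_1^3}-\int_{\tau_1}^{\tau_2}\frac{3J}{\tau^4}\,d\tau+o(T^{-3}).
\]
In view of \eqref{sub}, this means that
\begin{equation}\label{grow}
\cE(\tau_2)\le J-(\tau_2/\tau_1)^3\delta+o(1).
\end{equation}
By \eqref{E2} we then have $a(\tau_2)\ne A_Q$ for large $T$. So $a$ cannot reach $A_Q$ on $[\tau_1,\Lambda T]$, and \eqref{grow} holds with $\tau_2=\Lambda T$. By the choice of $\Lambda$,
\[
T^3F_{T,L}(\Lambda T)=\Lambda^{-3}\cE(\Lambda T)\le-\Lambda^{-3}+o(1).
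\]
Since $L$ is fixed and $\eta(T/8)\to0$, condition \eqref{crit} holds for large $T$. Proposition~\ref{prop:crit} concludes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

We first note that if $u$ invades, then $\|u(t)\|_6^6\gec t^3$ for large $t$. By the Sobolev inequality,
\begin{equation}\label{Agrow}
A(u(t))\gec t\qquad\text{for large }t .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Take $L=2$. If \eqref{crit} holds for some admissible $T$ and some $\tau_0$, then $u$ invades. Otherwise Lemma~\ref{lem:mono} gives
\[
T^3\iint_{t>0}\cD\,dx\,dt\le E+o(1)\qquad(T\to\infty).
\]
On the set $\{0<t<T,\ |x|<t+T/4\}$ we have $\zeta=1$, $|x|\le\frac58s$ and $\tau\simeq T$. Thus $\cD\gec T^{-4}|\p u|^2$ there. By Lemma~\ref{lem:ext}, the region $|x|\ge t+T/4$ contributes $o(1)$ to $\|\p u(t)\|_2^2$. This proves (2). By \eqref{Agrow}, the alternatives (1) and (2) exclude each other.

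It follows that $u$ invades if and only if \eqref{crit} holds with $L=2$ for some admissible $T$ and some $\tau_0$. For fixed $T$ and $\tau_0$, admissibility and \eqref{crit} are strict inequalities between continuous functions of the data. Hence the set of invading data is open.

If $E<0$, then (2) is impossible. If $E=0$ and (2) holds, then $A(u(t))<A_Q$ at some time $t$. At that time $0\ge\frac12\|u_t\|_2^2+g(A(u))$ by \eqref{sharp}. Since $g>0$ on $(0,A_Q)$, we conclude that $\vec u=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:front}]
Let $|\omega|=1$ and $p:=e+u_t\,\omega\cdot\na u$. Then $p\ge V(u)$. For a bounded Lipschitz function $f$, the conservation laws \eqref{cons} give
\begin{equation}\label{null}
\frac d{dt}\int f(t-x\cdot\omega)\,p\,dx=\int f'(t-x\cdot\omega)\,(u_t+\omega\cdot\na u)^2\,dx .
\end{equation}
For a large number $l$, let $f=1$ on $(-\infty,l]$, let $f=0$ on $[2l,\infty)$, and let $f$ be affine in between. Consider the cylinder
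\[
Z:=\{y\in\R^3\mid l<-y\cdot\omega<2l,\ \ |y-(y\cdot\omega)\omega|<l\}.
\]
On the null lines $x=y+t\omega$ with $y\in Z$ we have $f'=-1/l$. At time $t=3l$ these lines lie in $|x|\le\sqrt5\,l<\frac34t$. Since $u(0)\in L^2$ and $|Z|=\pi l^3$, it follows from \eqref{inv} that
\begin{align*}
l^3&\lec\int_Z|u(3l,y+3l\omega)-u(0,y)|^2\,dy\\
&\le3l\int_0^{3l}\int_{Z+t\omega}(u_t+\omega\cdot\na u)^2\,dx\,dt
\end{align*}
for large $l$, uniformly in $\omega$. Integrating \eqref{null}, we obtain for all $t\ge3l$
\[
\int f(t-x\cdot\omega)V(u(t))\,dx\le C(\vec u(0))-cl .
\]
As $V\ge V(b)$, the set $\{V(u(t))<0,\ x\cdot\omega>t-2l\}$ has measure at least $2$ if $l$ is large. Where $V(u)<0$ one has $|u|\gec1$. By Lemma~\ref{lem:ext}, the part of this set in $|x|\ge t+3l$ therefore has measure at most $1$ for large $l$. Take $m=3l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:above}]
We may assume that $c_*\le c_1\min(1,\sqrt{c_0})$ in Theorem~\ref{thm:onepass}. Put
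\[
\e_*:=c_*\min(R_*,\e_1),\qquad R:=\e/c_*,\qquad C_Q:=C_*/c_* .
\]
By Lemma~\ref{lem:coer}, $|A(u(t))-A_Q|\ge c_1R$ whenever $d(t)\ge R$. So $A(u)-A_Q$ has a constant sign on each connected component of $\{t\ge0\mid d(t)>R\}$. We call the component \emph{outer} if this sign is positive. Every $t\ge0$ with $\vec u(t)\in\cO_\e$ belongs to an outer component.

If $u$ invades, then $\vec u(t)\in\cO_\e$ for large $t$ by \eqref{Agrow}. Suppose that $u$ does not invade. By Proposition~\ref{prop:out} with $\ka=c_1R$, applied after a time translation, every outer component is bounded. If such a component does not contain $0$, then $d=R$ at both of its endpoints, and $d\le C_*R=C_Q\e$ on it by Theorem~\ref{thm:onepass}. We conclude that
\begin{equation}\label{last}
\begin{gathered}
\text{all $t\ge0$ with $\vec u(t)\in\cO_\e$ lie in a bounded}\\
\text{outer component which contains $0$.}
\end{gathered}
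\end{equation}
In particular, $\vec u(t)\notin\cO_\e$ for large $t$, and so $A(u(t))$ is bounded for $t\ge0$. By \eqref{Vlow} and the conservation of energy, $\vec u(t)$ is bounded in $\HH$. This proves the dichotomy.

For the last assertion we may take $t_0=0$. Then $0$ does not belong to an outer component. Hence $\vec u(t_1)\in\cO_\e$ contradicts \eqref{last}, unless $u$ invades.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $E\le J$. If $A(u(t))=A_Q$ at some time, then $d(t)=0$ by Lemma~\ref{lem:var}, and $u$ is a static translate of $Q$. So in (1)--(3) the sign of $A(u)-A_Q$ is preserved. Now (1) follows from \eqref{Vlow}. In (2), the inequality $g(A(u(t)))\le E<J$ gives $A(u(t))\ge A_Q+\ka$ on $\R$ for some $\ka\in(0,1]$, and Proposition~\ref{prop:out} applies in both time directions. Part (3) follows from Theorem~\ref{thm:above}, since $\e$ is arbitrary.

For (4), note that $\LR{\mathcal L(x\cdot\na Q),x\cdot\na Q}=-A_Q$ by \eqref{scal}. Hence $\mathcal L\psi=-\nu^2\psi$ for some $\nu>0$ and some $\psi$ with $\|\psi\|_2=1$. By \eqref{Lpos} we may assume that $\LR{\na Q,\na\psi}>0$. The solution with data $(Q,\e\psi)$ has $E=J+\e^2/2$ and $d(0)\le\e$. On bounded time intervals,
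\[
\vec u(t)=(Q,0)+\e\bigl(\nu^{-1}\sinh(\nu t)\psi,\ \cosh(\nu t)\psi\bigr)+O_\HH(\e^2).
\]
Fix $t_1>0$ with $\cosh(\nu t_1)>2C_Q$. For small $\e$ we then have $\vec u(t_1)\in\cO_\e$ and $A(u(-t_1))<A_Q$. By Theorem~\ref{thm:above}, $u$ invades, and $u(t-t_1)$ is the desired solution.
\end{proof}

\appendix

\section{The solution outside a light cone}

For a solution $u$ and $R>0$ let
\[
\eta(R)^2:=\int_{|x|>R}\bigl(|\p u|^2+u^2\bigr)(0,x)\,dx .
\]

\begin{lem}\label{lem:ext}
For every $\theta\in[0,1)$ there is $\eta_\theta>0$ with the following property. If $\eta(R)\le\eta_\theta$, and $H\ge0$ is a Lipschitz function on $\R^3$ with $|\na H|\le\theta$, then
\[
\int_{|x|>H(x)+R+1}\bigl(|\p u|^2+u^2+|V(u)|\bigr)(H(x),x)\,dx\le C_\theta\,\eta(R)^2 .
\]
\end{lem}

\begin{proof}
Multiply the data by a cut-off which vanishes on $|x|\le R$ and equals $1$ on $|x|\ge R+1$. By the finite speed of propagation, the resulting solution $\tilde u$ agrees with $u$ on $|x|>t+R+1$. Its data have norm $O(\eta(R))$, and by approximation we may assume that they lie in $C_c^\infty$. For $0\le\si\le1$ put
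\[
v_\si(x):=\tilde u(\si H(x),x),\qquad Y(\si):=\int|\p\tilde u|^2(\si H(x),x)\,dx .
\]
The energy of $\tilde u$ equals the integral of $e+\si\tilde u_t\na H\cdot\na\tilde u$ over the graph of $\si H$. Since $\|\na v_\si\|_2^2\lec Y(\si)$, we deduce from \eqref{Vlow} and the Sobolev inequality that
\[
\frac{1-\theta}2Y(\si)+\frac\mu4\|v_\si\|_2^2\lec\eta(R)^2+Y(\si)^3 .
\]
Now $Y$ is continuous and $Y(0)\lec\eta(R)^2$. Hence $Y(1)+\|v_1\|_{H^1}^2\le C_\theta\eta(R)^2$ if $\eta_\theta$ is small. Finally, $|V(u)|\lec u^2+u^4$ and $H^1\subset L^4$.
\end{proof}

\section{A weak-type constancy lemma}

Let $B_r\subset\R^4$ be the ball of radius $r$ centered at the origin.

\begin{lem}\label{lem:CZ}
Let $f$ be a function and $S$ a matrix field, both in $L^1(B_4)$, such that $\na f=\dv S$. Then there is a constant $c$ such that for all $\alpha>0$
\[
|\{X\in B_1\mid|f(X)-c|>\alpha\}|\lec\alpha^{-1}\|S\|_{L^1(B_4)} .
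\]
\end{lem}

\begin{proof}
By mollification we may assume that $f$ and $S$ are smooth near $\overline{B_3}$. Let $S':=S1_{B_3}$ and $f_1:=\Delta^{-1}\dv\dv S'$. By the Calder\'on--Zygmund theorem, $f_1$ is bounded in weak $L^1$ by $C\|S\|_1$. The function $f_2:=f-f_1$ is harmonic in $B_3$. Let $\phi$ be a smooth radial function of integral $1$, supported in $B_1$. By the mean value property, on $B_1$
\[
\na f_2=\phi*\na f_2=\phi*\dv S-\phi*\na f_1 .
\]
Both terms are convolutions of $S'$ with bounded kernels, namely with $\p_i\phi$ and $\na\Delta^{-1}\p_i\p_j\phi$. Hence $|f_2-f_2(0)|\lec\|S\|_1$ on $B_1$, and we take $c=f_2(0)$.
\end{proof}

\section{Table of notation}

{\small
\begin{center}
\begin{tabular}{l|l|l}
\hline
symbols & description & defined in\\
\hline
$V$, $b$ & potential, true vacuum & \eqref{KG}\\
$e$, $E$, $P$ & energy density, energy, momentum & Section 1\\
$Q$, $J$, $\mathcal L$ & critical bubble, its energy, linearization & Sections 1, 2\\
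$A$, $A_Q$, $g$ & Dirichlet integral, sharp lower bound & Section 1, \eqref{sharp}\\
$d_Q$, $\cO_\e$ & distance to the bubbles, outer region & Section 1\\
\hline
$s$, $\tau$, $\Sigma_\tau$, $D$ & hyperboloidal coordinates & Section~\ref{sec:hyp}\\
$\zeta$, $\chi$, $F$, $\cD$ & weights, monotone functional, dissipation & Section~\ref{sec:hyp}\\
$\cE$, $a$, $k$ & energies on $\Sigma_\tau$ & Section~\ref{sec:out}\\
$\eta(R)$ & size of the data outside a ball & Appendix A\\
\hline
\end{tabular}
\end{center}}

\end{document}
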